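\documentclass[a4paper, reqno, 12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\o{\omega}
\def\s{\sigma}
\def\t{\tau}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CY}{\mathcal Y}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\ach}{\widehat{\ch}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
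\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Non-ordinary loci and heights]{On the non-ordinary loci and the heights of subvarieties of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maillot and R\"ossler conjectured that the arithmetic Chern characters of the eigenbundles of an abelian scheme are given by logarithmic derivatives of Artin $L$-functions. We prove the numerical form of this conjecture, modulo logarithms of bad primes and in degrees at least two, along every subvariety of a unitary Shimura variety which has a compact real place and at most one real place of higher rank. The signature at that place is arbitrary and the characters may be non-abelian. In odd degrees we require the CM field to contain an imaginary abelian field. The Euler factor at $p$ comes from a modification of the Hodge bundles along the non-ordinary locus at $p$.
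\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} At a good prime, the reduction of a Shimura variety of PEL type is generically $\mu$-ordinary \cite{We}. He and Nie \cite{HN} determined what remains of this fact at parahoric level. These results concern one prime at a time. Here we ask what the non-ordinary loci at all primes add up to.

In dimension zero, the answer was proposed by Colmez \cite{Co}. The $p$-adic periods of a CM abelian variety produce Euler factors of Artin $L$-functions, and their regularized sum should be the Faltings height. Maillot and R\"ossler \cite{MR1, MR2} extended this conjecture to families over a base of any dimension. We show that in degrees at least two the sum over the primes converges, and that in many cases it does compute the height.

\subsection{} Let $E$ be a CM field and let $Y$ be a projective variety over $\ov\BQ$. Let $\CA\to Y$ be an abelian scheme with an action of $O_E$ and a polarization $\lambda$ inducing complex conjugation on $E$. The bundle $H^{1,0}\oplus H^{0,1}$, with its Hodge metric, is the orthogonal sum of the eigenbundles
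$$H_\t=\o_\t\oplus\eta_\t,\qquad \t: E\to\ov\BQ .$$
They have a common rank $n$. If $r_\t$ is the rank of $\o_\t\subset H^{1,0}$, then $r_\t+r_{\bar\t}=n$. We say that $\t$ is {\it definite} if $\min(r_\t,r_{\bar\t})=0$, and of {\it higher rank} if $\min(r_\t,r_{\bar\t})\ge 2$.

Let $\Sigma$ be the set of primes dividing $2\deg(\lambda)\,{\rm disc}(E)$, and put $\Lambda=\sum_{p\in\Sigma}\ov\BQ\log p$. Let $l\ge2$. A cycle $\a$ of dimension $l-1$ on $Y$ has a normalized height $\<\ach_l(H_\t),\a\>\in\BC/\Lambda$, see \S\ref{flat}. For $p\notin\Sigma$, let $\delta_{p,m}(\t,\t')$ be the proportion of the elements $\s$ in the arithmetic Frobenius class at $p$ with $\s^m\t=\t'$. With $\gamma$ denoting Euler's constant, set
$$Z_l(\t,\t')=\sum_{p\notin\Sigma}\sum_{m\ge1}\delta_{p,m}(\t,\t')\frac{\log p}{p^{ml}},\qquad \kappa_l=\log 2\pi+\gamma-\frac12\sum_{j<l}\frac1j .$$
By the {\it Maillot--R\"ossler formula} for $(\t,l,\a)$ we mean the equality in $\BC/\Lambda$
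\begin{equation}\label{MR}
\<\ach_l(H_\t),\a\>=-\Big(\kappa_l\ch_{l-1}(\o_\t)+\sum_{\t'}Z_l(\t,\t')\ch_{l-1}(\o_{\t'})\Big)\cdot\a .
\end{equation}
Suppose that $E\subset\ov\BQ$ is Galois over $\BQ$, and let $\chi$ be an irreducible character with $L(1-l,\chi)\ne0$. By Schur's lemma and the functional equation, (\ref{MR}) gives
\begin{equation}\label{artin}
\sum_\t\chi(\t)\<\ach_l(H_\t),\a\>=-\Big(\frac1{\chi(1)}\frac{L'}{L}(1-l,\chi)+\frac12\sum_{j<l}\frac1j\Big)\sum_\t\chi(\t)\ch_{l-1}(\o_\t)\cdot\a .
\end{equation}
Up to the normalization of characters, this is the numerical form of the conjecture in \cite{MR1, MR2}.

Our main result, contained in Theorem \ref{all}, is the following.

\begin{theorem}\label{main}
Assume that some embedding of $E$ is definite, and that at most one conjugate pair of embeddings is of higher rank. Let $l\ge2$. If $l$ is odd and there is a pair of higher rank, assume also that $E$ contains an imaginary abelian field. Then (\ref{MR}) holds for every $\t$ and every cycle $\a$ of dimension $l-1$ on $Y$.
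\end{theorem}

The base $Y$ and the cycle $\a$ are arbitrary, and so is the signature at the place of higher rank. Theorem \ref{all} also allows several places of higher rank, provided that they are distinguished by their restrictions to the maximal abelian subfield of $E$. Along the way we need the case of tautological cycles on the Shimura variety itself, which we treat without any restriction on the places of higher rank (Theorem \ref{taut}).

\subsection{} Let us recall the earlier work. For abelian fields the conjecture is proved in \cite{MR2} by the equivariant arithmetic Riemann--Roch theorem, and we use this result. That method needs an automorphism of finite order, so it reaches only Dirichlet characters. Arithmetic volumes involving Dirichlet characters were also computed in \cite{BBK, Ko, Ho, BH}. For Dedekind zeta functions of arbitrary totally real fields, there are the formulas of Yuan \cite{Yu} for Shimura curves and of Guo \cite{Gu} for ball quotients. They compute one number, the height of the Shimura variety itself. In degree one there is the averaged Colmez formula \cite{AGHM, YZ2}. A function field analogue of the volume formulas is studied in \cite{FYZ}.

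\subsection{} The proof uses positivity. Let $L$ be a nef line bundle built from $H_\t$ alone. Since $L$ sees only one factor of the symmetric domain, its numerical dimension is small. Over the integers $L$ is not nef, for two reasons: it is negative on some curves in characteristic $p$, and points can have negative height. We remove the first defect at all $p\le X$ by passing to the Hodge--Tate lattices, and in section 2 we show that each such step costs exactly one Euler factor. The second defect is only of size $\log X$. In section 3 we deduce from the arithmetic Hodge index theorem that the relevant modified heights tend to zero as $X\to\infty$. In section 4 we combine this with the abelian case.

The Hodge--Tate lattices are due to Scholze \cite{Sc} and Pilloni--Stroh \cite{PS}. Our local computation is a version in families of that of Colmez. The lower bound for heights is an instance of Bost's slope method \cite{Bo}; compare \cite{Ga}.

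\subsection{} We do not obtain the whole conjecture. We say nothing about $l=1$ or about the coefficients of $\log p$ for $p\in\Sigma$, and we compute heights and not classes in arithmetic Chow groups. When two places of higher rank are not distinguished by the abelian subfield, the case of arbitrary cycles remains open; see \S\ref{open}.

\section{Preliminaries}

\subsection{} {\bf From now on we assume that some embedding of $E$ is definite.}

Then every fiber of $\CA$ has potentially good reduction at every prime. Indeed, the Lie algebra of a nonzero toric part of the Raynaud extension would be a free $E\otimes\ov\BQ_p$-module, which would force $r_\t\ge1$ for all $\t$.

Let $K$ be a number field containing all conjugates of $E$, which we enlarge when needed. Consider the moduli scheme over $O_K[1/\Sigma]$ of abelian schemes with an $O_E$-action of type $(r_\t)$, a compatible polarization of degree $\deg\lambda$, and a level $4$ structure. It is smooth and projective, and $\det H^{1,0}$ is ample on it \cite{La}. A connected finite \'etale cover of $Y$ maps to a component $\CS$ whose generic fiber $S$ is geometrically connected. We use cycles with rational coefficients, so it suffices to prove (\ref{MR}) on $S$.

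Fix a CM type $\Phi$. Then $\dim S=\sum_{\t\in\Phi}r_\t r_{\bar\t}$, and we may assume that $n\ge2$.

\subsection{}\label{flat} Let $\mathcal X$ be smooth and projective over $O_K[1/\Sigma]$. We use the arithmetic Chow ring and the height pairing of \cite{GS, BGS}, with all degrees divided by $[K:\BQ]$. Call $\hat z\in\widehat{CH}{}^j(\mathcal X)_\BQ$ {\it flat} if its curvature form is zero and its restriction to each closed fiber is numerically trivial. For a $(j-1)$-cycle $\a$ on the generic fiber, let $\<\hat z,\a\>\in\BC/\Lambda$ be the height of its Zariski closure. Vertical cycles and Green currents pair to zero with a flat class. Hence $\<\hat z,\a\>$ depends only on the rational equivalence class of $\a$, and
\begin{equation}\label{proj}
\<\hat z\,\hat w,\a\>=\<\hat z,w\cap\a\>
\end{equation}
for every arithmetic class $\hat w$ with generic part $w$.

The classes $\ach_l(H_\t)$, $l\ge1$, are flat. The vanishing of their curvature follows from Griffiths' formula for the curvature of Hodge bundles. On a closed fiber with Frobenius element $\s$, the Hodge and conjugate filtrations of de Rham cohomology give $\ch_l(H_{\s\t})=p^l\ch_l(H_\t)$. As $\s$ has finite order, both sides vanish.

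We note two more facts.

(a) The polarization identifies $H_{\bar\t}$ with $H_\t^\vee$, isometrically up to a constant factor. Hence $\ach_l(H_{\bar\t})=(-1)^l\ach_l(H_\t)$ for $l\ge2$.

(b) The monodromy of $\det H_\t$ consists of units of $O_E$ all of whose absolute values are $1$, so it is finite. Hence a power of the hermitian line bundle $\det H_\t$ comes from $\Spec O_K[1/\Sigma]$.

\subsection{} Let $\CF\to\CS$ classify complete flags in $\o_\t$ and $\eta_\t$ for all $\t\in\Phi$, and let $F$ be its generic fiber. Then $\dim F=|\Phi|\,\nu_0$, where $\nu_0=n(n-1)/2$.

Fix $\t\in\Phi$ and write $r=r_\t$, $s=r_{\bar\t}$. Let $x_1,\dots,x_s$ be the graded pieces of $\eta_\t$ and $x_{s+1},\dots,x_n$ those of $\o_\t$, each list starting with the line subbundle. We write line bundles additively, and we write $x_\t$ for this $n$-tuple when $\t$ varies. Put
$$L_j=-(x_1+\dots+x_j)\quad(j\le s),\qquad L_j=x_j+\dots+x_n\quad(j>s).$$
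The $L_j$ form a basis of the lattice spanned by the $x_i$. Each is the determinant of a quotient bundle of
$$\Omega=H^{1,0}\oplus(H^{0,1})^\vee=\Lie(\CA\times\CA^\vee)^\vee .$$
Since $\Omega$ is Griffiths semipositive, the $L_j$ have semipositive curvature.

Let $I\subset\BQ[x_1,\dots,x_n]$ be the ideal generated by $q_k=\sum_ix_i^k/k!$ for $1\le k\le n$. Its elements are numerically trivial. The quotient ring is the cohomology ring of the flag variety of $GL_n$. We denote by ${\rm pt}_\t$ a generator of its top degree part, which lies in degree $\nu_0$.

We call {\it tautological} the polynomials in all the $x_\t$ on $F$, and the polynomials in the Chern classes of all the $\o_\t,\eta_\t$ on $S$. Both varieties carry an ample tautological class. Hence $\prod_{\t\in\Phi}{\rm pt}_\t\ne0$, and modulo numerical equivalence the tautological rings are the cohomology rings of a product of flag varieties and of a product of Grassmannians. In particular they satisfy Poincar\'e duality.

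\subsection{} We use the following result from \cite[\S7]{MR2}. Recall that the class of a form of top degree has as its arithmetic degree one half of its integral.

\begin{theorem}[Maillot--R\"ossler]\label{abelian}
Let $E_0\subset E$ be abelian over $\BQ$, and let $\chi$ be a character of ${\rm Gal}(E_0/\BQ)$ of parity $(-1)^l$. Then (\ref{artin}) holds for the eigenbundles of $O_{E_0}$ and for every cycle $\a$.
\end{theorem}

The exact constant will be used only for the trivial character and for the quadratic character of $\BQ(i)$.

\section{The non-ordinary loci and the Hodge--Tate lattices}

\subsection{}\label{model} Fix $\t\in\Phi$. Let $Y\to F$ be a morphism from an irreducible projective variety. After replacing $Y$ by a generically finite cover, there is a normal projective flat $O_K$-model $\CY$ such that
\begin{itemize}
\item the morphism extends to $\CY[1/\Sigma]\to\CF$;
\item $\CA$ extends to an abelian scheme over $\CY$ with its $O_E$-action;
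\item the quotient bundles of $\Omega$ that define the $L_j$ extend to quotient bundles on $\CY$.
\end{itemize}
The second point follows from Gabber's lemma \cite{De} and potentially good reduction. The other two are obtained by taking closures of graphs. Thus the $L_j$ and the $x_i$ are line bundles on $\CY$. By a {\it cover} of $\CY$ we mean a normal integral scheme which is projective, surjective and generically finite over $\CY$. Intersection numbers on a cover are divided by its degree.

Let $P\in I$ be homogeneous, say $P=\sum_{k\le n}q_kP_k$. For a cycle $Z$ of dimension $\deg P-1$ on $F$ or $Y$, and $p\notin\Sigma$, set
$$e_p(P,Z)=\log p\sum_{k\le n}\sum_{m\ge1}\sum_{\t'}\frac{\delta_{p,m}(\t,\t')}{p^{mk}}\ \ch_{k-1}(\o_{\t'})P_k(x)\cdot Z .$$
This does not depend on the $P_k$, because the $q_k$ form a regular sequence and are numerically trivial. The aim of this section is to prove

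\begin{proposition}\label{local}
For each prime $p$ there are a cover of $\CY$ and Cartier divisors $D_i$ on it, supported above $p$, such that the line bundles $x_i'=x_i+D_i$ have the following properties.

(1) The corresponding combinations $L'_j$ are nef on the fibers above $p$.

(2) If $p\notin\Sigma$, then $0\le D_i\le\frac1{p-1}\dv(p)$.

(3) If $p\notin\Sigma$, $P\in I$ has degree $\dim Y$, and $\ov D$ is a hermitian line bundle on $\CY$, then the arithmetic intersection numbers satisfy
$$P(x')\cdot\ov D-P(x)\cdot\ov D=e_p(P,D).$$
\end{proposition}

\subsection{} Let $\CY^+$ be the normalization of $\CY$ in an algebraic closure of its function field, and let $\CO$ be its structure sheaf. Finitely presented data on $\CY^+$ descend to a finite cover of $\CY$. We fix compatible rational powers of $p$.

For an affine open $\Spec R\subset\CY^+$, the $p$-adic completion $\hat R$ is perfectoid. Put $\varpi=p^\flat$ and $\xi=p-[\varpi]\in W(\hat R^\flat)$, so that $\hat R^\flat/\varpi=R/p$. Let $M$ be the first prismatic cohomology of $\CA$ relative to the prism $(W(\hat R^\flat),\xi)$. We recall the following from \cite{BS} and \cite[\S4]{AL}. Everything is compatible with localization and with the action of $O_E$, and we trivialize the Breuil--Kisin twist by $\xi$.

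(a) The module $M$ is finite projective, and there is an exact sequence
$$0\to H^{0,1}\otimes\hat R\to M/\xi\to H^{1,0}\otimes\hat R\to0 .$$
The Frobenius $\varphi^*M\to M$ is injective, with cokernel $H^{1,0}\otimes\hat R$.

(b) The Tate module $T$ of $\CA$ consists of sections over $\CY^+$. These define a $\varphi$-equivariant map $u:M\to T^\vee\otimes W(\hat R^\flat)$. Cartier duality gives a map $v$ in the other direction such that $uv$ and $vu$ are multiplication by the period $\varphi^{-1}([\epsilon]-1)$ of $\mu_{p^\infty}$. Modulo $\xi$ this period is $\zeta_p-1$, a unit times $p^{1/(p-1)}$.

\subsection{} We first prove (1) for $p\in\Sigma$, following \cite{PS}. Apply (a) and (b) to $\CA\times\CA^\vee$. For each $b$ we obtain, on a finite cover, a map from a trivial bundle to $\Omega/p^b$ whose cokernel is killed by $p$. Suppose that $L_j$ is the determinant of a quotient of rank $k$, and take $b=k+1$. The $k$-th exterior power gives sections of $L_j/p^b$ generating $\mathfrak aL_j/p^bL_j$, for an ideal $\mathfrak a$ containing $p^k$. Blow up $\mathfrak a$ and put $L_j'=\mathfrak aL_j$. Since $p^bL_j\subset pL_j'$, the same sections generate $L_j'/p$. So $L_j'$ is nef above $p$. The $L_j'$ determine the $x_i'$.

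\subsection{} In the rest of this section $p\notin\Sigma$. In particular $p$ is odd. We work above one prime $\mathfrak p\mid p$ of $K$, with Frobenius element $\s$.

Let $Q$ be a finitely presented $\CO$-module of Tor-dimension at most $1$ which is killed by a power of $p$. On a finite cover it has a resolution $0\to E_1\to E_0\to Q\to0$ by vector bundles. Let $c_k(Q)$ be the part of degree $k$ of its localized Chern character \cite[\S18.1, \S20.1]{Fu}. This is a cycle on the special fiber. We regard it as a linear form on products of line bundles coming from $\CY$. We normalize it so that $c_k(\mathcal E/p)=\ch_{k-1}(\mathcal E)\cap[Y]$ for a vector bundle $\mathcal E$ on $\CY$. The form $c_k$ is additive in short exact sequences and may be computed on any cover.

We will use the following remark. Suppose that $f,g$ are square matrices over $\CO/p$ with $fg=gf=p^e$, where $0<e<1$. For any lifts, $\tilde f\tilde g$ is $p^e$ times a matrix invertible near the special fiber. So $\tilde f$ is injective, $p^e\tilde f^{-1}$ is integral there, and $\tilde f$ and $f$ have the same cokernel. In particular $c_k({\rm coker}f)$ is defined.

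\begin{lemma}\label{frob}
Let ${\rm Fr}$ be the Frobenius of $\CO/p$. If $Q$ is as above and is killed by $p^e$ with $pe<1$, then $c_k({\rm Fr}^*Q)=p^kc_k(Q)$.
\end{lemma}

\begin{proof}
After a blow-up, $E_0$ and $E_1$ carry complete flags which agree generically. Let $N_i$ and $N_i-B_i$ be their graded pieces, where the $B_i$ are effective vertical divisors. Then $Q$ has a filtration with graded pieces $N_i|_{B_i}$, and its localized Chern character is $\sum_i(e^{N_i}-e^{N_i-B_i})$.

Locally $E_1\to E_0$ is a triangular matrix $f$. Raising its entries to the $p$-th power gives a triangular lift of ${\rm Fr}^*f$. By the remark above, applied with exponent $pe$, the cokernel of this lift is ${\rm Fr}^*Q$. Thus the induced filtration of ${\rm Fr}^*Q$ has graded pieces $(pN_i)|_{pB_i}$, and the lemma follows.
\end{proof}

As $p$ is unramified in $E$, the $\hat R^\flat$-modules $M/p$ and $T^\vee\otimes\hat R^\flat$ split into eigenspaces $M_\t$ and $\CT_\t$. The bundle $\CT_\t$ is trivial of rank $n$. Let $Q_\t$ be the cokernel of $u:M_\t\to\CT_\t$. By (b) it is an $\CO$-module killed by $p^{1/(p-1)}$, and $c_k(Q_\t)$ is defined.

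\begin{lemma}\label{euler}
For $k\ge1$ we have $c_k(Q_\t)=\sum_{m\ge1}p^{-mk}\ch_{k-1}(\o_{\s^m\t})\cap[Y]$.
\end{lemma}

\begin{proof}
The inclusions $\varphi^*M_\t\subset M_{\s\t}\subset\CT_{\s\t}=\varphi^*\CT_\t$ and (a) give an exact sequence of $\hat R^\flat$-modules
$$0\to\o_{\s\t}/p\to\varphi^*Q_\t\to Q_{\s\t}\to0 .$$
Pull it back by $\varphi^{-1}$. We get an exact sequence of $\CO$-modules with middle term $Q_\t$. By Lemma \ref{frob}, the pullback multiplies $c_k(Q_{\s\t})$ by $p^{-k}$. The same holds for $\o_{\s\t}/p^{1/p}$, and hence for $\o_{\s\t}/p$, which is a successive extension of $p$ copies of it. Therefore
$$c_k(Q_\t)=p^{-k}\big(\ch_{k-1}(\o_{\s\t})\cap[Y]+c_k(Q_{\s\t})\big).$$
This holds for every embedding, so we may iterate it.
\end{proof}

\subsection{} We now prove Proposition \ref{local} for $p\notin\Sigma$. Put $e=1/(p-1)\le1/2$. By (a), the bundle $M_\t/\varpi$ on $\CY^+/p$ has a complete flag with graded pieces $x_i/p$. Descend this bundle, its flag, $u$ and $v$ to a finite cover. Locally, lift the flagged bundle to one with graded pieces $x_i$, and lift $u$ to a map $\tilde u$ into the trivial bundle of rank $n$. Since $p^e\tilde u^{-1}$ is integral, two such lifts differ by an automorphism of the target which is congruent to $1$ modulo $p^{1-e}$.

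In particular the ideal of $i\times i$ minors of $\tilde u$ on the $i$-th step of the flag does not depend on the lift. Blow up these ideals. Then the saturations of the images of the steps form a complete flag in the target. Its graded pieces are $x_i'=x_i+D_i$ for globally defined divisors $D_i$. In adapted bases $\tilde u$ is triangular, and its diagonal entries are equations for the $D_i$. The integrality of $p^e\tilde u^{-1}$ now gives (2).

Modulo $p^{1-e}$, the local flags glue, together with the identifications of their graded pieces. So on the reduced special fiber, the $x_i'$ are the graded pieces of a flag in a trivial bundle. This proves (1). It also shows that $q_k(x')$ is numerically trivial on that fiber for $k\ge1$.

Since $1-e\ge e$, the local flags induce a global filtration of $Q_\t$ with graded pieces $x'_i|_{D_i}$. Hence the vertical cycle $q_k(x')-q_k(x)$ represents the localized Chern character of $Q_\t$ in degree $k$. Now write
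$$P(x')-P(x)=\sum_k\big(q_k(x')-q_k(x)\big)P_k(x)+\sum_kq_k(x')\big(P_k(x')-P_k(x)\big).$$
The second sum contributes zero, because $P_k(x')-P_k(x)$ is vertical. Above $\mathfrak p$, the first sum contributes $\frac{[K_{\mathfrak p}:\BQ_p]}{[K:\BQ]}\log p\cdot\sum_kc_k(Q_\t)\cdot P_k(x)D$. Summing over $\mathfrak p$ averages over the Frobenius class, and (3) follows from Lemma \ref{euler}. \qed

\section{Heights and the Hodge index theorem}

\subsection{} We keep the model $\CY$ of \S\ref{model}. Let $B=\CA\times\CA^\vee$, with structure map $\pi$. Choose a symmetric, rigidified, relatively ample line bundle $\CL$ on $B$, with the metric whose curvature is translation invariant on the fibers and for which the rigidification is isometric. Choose an arithmetically ample hermitian line bundle $\ov A$ on $\CY$ such that $\pi_*\CL\otimes A$ and $H^1_{dR}(B/\CY)\otimes A$ are globally generated. Constants denoted by $C$, and implied constants, may depend on these data.

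\begin{lemma}\label{nef}
(1) The $\BQ$-line bundle $L_j+\frac npA$ is nef on the fibers above $p$.

(2) For every $y\in Y(\ov\BQ)$ and every integer $X\ge2$,
$$h_{L_j}(y)\ge-\frac CX\,h_A(y)-C\log X .$$
\end{lemma}

\begin{proof}
Let $L_j$ be the determinant of the quotient $W^\vee$ of $\Omega$, of rank $k\le n$.

(1) In characteristic $p$, the conjugate filtration gives a surjection $H^1_{dR}(B)\to{\rm Fr}^*\Omega$. So ${\rm Fr}^*W^\vee\otimes A$ is globally generated, and $pL_j+kA$ is nef.

(2) We specialize at $y$ and work over the integers of a large number field. Then $W$ is a direct summand of $\Lie B_y$. Among a fixed finite set of generators of $\pi_*\CL\otimes A$, one gives a nonzero integral section $\theta\in H^0(B_y,\CL)\otimes A_y$. Its sup norms are at most $C$.

Choose a multiple $m$ of $3$ with $3X\le m^2\le CX$. As $\CL^3$ is very ample, $\CL^{m^2}=[m]^*\CL$ generates jets of order $X$ at the origin of the generic fiber. A finite subgroup of the theta group acts irreducibly on the sections of $\CL^{m^2}$. It preserves integrality and sup norms. So these sections are spanned by the translates of $[m]^*\theta$ under this finite group.

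Let $R=\binom{X+k}{k}$. Take a local basis $\partial_1,\dots,\partial_k$ of $W$, viewed as invariant vector fields, and a frame $f$ of $\CL^{m^2}$ near the origin compatible with the rigidification. We can choose translates $\theta_1,\dots,\theta_R$ with
$$\Delta=\det\big(\partial^a(\theta_i/f)(0)\big)_{|a|\le X,\ 1\le i\le R}\ne0 .$$
Changing $f$ multiplies the matrix by a unipotent one. Hence $\Delta$ defines a nonzero integral element of $(L_j^{\otimes w}\otimes A^{\otimes R})_y$, where $w=\frac1k\sum_{|a|\le X}|a|=RX/(k+1)$.

At a complex place, take the $\partial_i$ orthonormal and pull back to $\Lie B_y$. There we may take for $f$ a global frame of norm $\exp(-m^2|z|^2)$. The hermitian norm $|\cdot|$ is comparable to the Hodge norm, uniformly in $y$, because $Y(\BC)$ is compact. So $|\theta_i/f|\le e^{CX}$ on the unit polydisc of $W$. By Cauchy's inequalities, $\log\|\Delta\|\le CRX\log X$. The product formula gives
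$$w\,h_{L_j}(y)+R\,h_A(y)\ge-CRX\log X,$$
and we divide by $w$.
\end{proof}

\subsection{} A hermitian $\BQ$-line bundle $\ov N$ on an arithmetic variety is {\it nef} if its curvature is semipositive and its degree on every horizontal or vertical curve is nonnegative. Suppose that the variety is normal and projective, that its generic fiber has dimension $\nu+1$, and that $\ov N$ is nef and is big on the generic fiber. Then $\ov N^{\nu+2}\ge0$ by \cite{Zh}. Moreover, the arithmetic Hodge index theorem \cite{Mo, YZ} states that
$$\ov N^\nu\cdot\ov M^2\le0\quad\text{whenever}\quad N^\nu\cdot M=0\text{ on the generic fiber}.$$

Let $L=\sum a_jL_j$ with integers $a_j\ge0$, not all zero. Let $\nu\ge1$ be the integer with $L^\nu\notin I$ and $L^{\nu+1}\in I$. The class $\ov L^{\nu+1}$ is flat: its curvature is a power of a semipositive form and is cohomologically trivial, so it is zero.

\begin{theorem}\label{rigid}
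Let $Z$ be a $\nu$-cycle on $F$ with $L^\nu\cdot Z=0$. Then the series $\sum_{p\notin\Sigma}e_p(L^{\nu+1},Z)$ converges, and
$$\<\ov L^{\nu+1},Z\>+\sum_{p\notin\Sigma}e_p(L^{\nu+1},Z)=0\quad\text{in }\BC/\Lambda .$$
\end{theorem}

\begin{proof}
If $\dim F=\nu$, then $Z=0$. Otherwise choose an irreducible subvariety of dimension $\nu+1$ which contains the support of $Z$ and a $\nu$-dimensional subvariety on which $L^\nu$ is positive. On a resolution of it there is a divisor $D$ that pushes forward to a positive multiple of $Z$. Pass to $Y$ and $\CY$ as in \S\ref{model}, and extend $D$ to a hermitian line bundle $\ov D$, blowing up $\CY$ if necessary. On $Y$ we have
\begin{equation}\label{geom}
L^{\nu+1}=0,\qquad L^\nu\cdot D=0,\qquad L^\nu\cdot A>0 .
\end{equation}

Let $X>\max\Sigma$ be an integer. On a common cover, apply Proposition \ref{local} at all $p\le X$. This replaces $\ov L$ by $\ov L_X=\ov L+\sum_{p\le X}V_p$, where $V_p$ lies between $\pm\frac Cp\dv(p)$. We claim that
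\begin{equation}\label{limit}
\ov L_X^{\nu+1}\cdot\ov D=O(X^{-1/2}\log X).
\end{equation}
This implies the theorem. Indeed, the $V_p$ have disjoint supports, so their effects add up. Those with $p\in\Sigma$ change $\ov L^{\nu+1}\cdot\ov D$ by a fixed element of $\Lambda$, and each of the others changes it by $e_p(L^{\nu+1},D)$.

First, all arithmetic intersection numbers of $\ov L_X$, $\ov A$ and $\ov D$ are $O(\log X)$. To see this, note that above $p$ each of $L$, $L+V_p$, $A$, $D$ is a difference of two nef line bundles whose generic fibers belong to a fixed finite set. So $V_p$ changes such a number by $O(\log p/p)$.

Next, for a large integer $C$, put $\varepsilon=C/X$, and let $\ov N$ be $\ov L_X+\varepsilon\ov A$ with its metric rescaled so that all heights increase by $C\log X$. Then $\ov N$ is nef. On vertical curves this follows from Proposition \ref{local} (1) for $p\le X$ and from Lemma \ref{nef} (1) for $p>X$. On horizontal curves it follows from Lemma \ref{nef} (2), since $\sum V_p$ changes heights by $O(\log X)$. Clearly $N$ is big.

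By (\ref{geom}), there are rational numbers $t_1,t_2=O(1/X)$ such that $\ov M_1=\ov L_X-t_1\ov A$ and $\ov M_2=\ov D-t_2\ov A$ satisfy $N^\nu\cdot M_i=0$. Put $b_{ij}=\ov N^\nu\ov M_i\ov M_j$. The rescaling contributes $\nu C\log X\cdot(N^{\nu-1}M_iM_j)$ to $b_{ij}$, and $(\nu+2)C\log X\cdot N^{\nu+1}$ to $\ov N^{\nu+2}$. By (\ref{geom}) these geometric intersection numbers are $O(1/X)$, except for $i=j=2$. Hence
\begin{align*}
\ov N^{\nu+2}&=\ov L_X^{\nu+2}+O(X^{-1}\log X), & b_{11}&=\ov L_X^{\nu+2}+O(X^{-1}\log X),\\
b_{12}&=\ov L_X^{\nu+1}\ov D+O(X^{-1}\log X), & b_{22}&=O(\log X).
\end{align*}
Since $\ov N^{\nu+2}\ge0\ge b_{11}$, we get $b_{11}=O(X^{-1}\log X)$. The matrix $(b_{ij})$ is negative semidefinite, so $b_{12}^2\le b_{11}b_{22}=O(X^{-1}\log^2X)$. This proves (\ref{limit}).
\end{proof}

\subsection{} Let $\Xi_{\t,l}(\a)$ be the left side of (\ref{MR}) minus its right side. It is defined for cycles on $S$ and on $F$, compatibly with pushforward. By \S\ref{flat} (a) and the numerical triviality of $\ch_{l-1}(H_\t)$, we have $\Xi_{\bar\t,l}=(-1)^l\Xi_{\t,l}$.

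\begin{corollary}\label{cor}
Let $2\le l\le n$, let $P_0$ be a homogeneous polynomial of degree $\nu_0+1-l$, and let $Z$ be a $\nu_0$-cycle on $F$ with ${\rm pt}_\t\cdot Z=0$. Then $\Xi_{\t,l}(P_0(x_\t)\cap Z)=0$.
\end{corollary}

\begin{proof}
If all $a_j>0$, then $\nu=\nu_0$, and $L^{\nu_0}$ is a nonzero multiple of ${\rm pt}_\t$ modulo $I$. The powers $L^{\nu_0+1}$ of these $L$ span all polynomials of degree $\nu_0+1$. So the conclusion of Theorem \ref{rigid} holds with $L^{\nu+1}$ replaced by $P=q_lP_0$.

The class $P(\ov x)$ differs from $\ach_l(H_\t)P_0(\ov x)$ by the product of a Bott--Chern form with $P_0(c_1(\ov x))$. At each complex place, this product is locally the pullback of an invariant form of top degree on the flag domain $U(r,s)/U(1)^n$. It is therefore a constant multiple of $c_1(\ov L)^{\nu_0}$, and its integral over $Z$ is zero. Thus
$$\<\ach_l(H_\t),P_0\cap Z\>+\sum_{\t'}Z_l(\t,\t')\ch_{l-1}(\o_{\t'})P_0\cdot Z=0 .$$
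Finally, $\ch_{l-1}(\o_\t)P_0$ is a multiple of ${\rm pt}_\t$ modulo $I$, so the term with $\kappa_l$ vanishes as well.
\end{proof}

\section{The Maillot--R\"ossler formula}

We first treat the tautological cycles.

\begin{theorem}\label{taut}
The formula (\ref{MR}) holds for all $\t$, all $l\ge2$ and all tautological cycles $\a$ on $S$.
\end{theorem}

\begin{proof}
It suffices to treat $\t\in\Phi$ and a cycle $\a=\prod_{\t'\in\Phi}\a_{\t'}$ on $F$, where $\a_{\t'}$ is a monomial in $x_{\t'}$ of degree $d_{\t'}$. We have $\sum_{\t'}(\nu_0-d_{\t'})=l-1$. Assume first that $l\le n$. We claim that

(a) $\Xi_{\t,l}(\a)=0$, unless $d_{\t'}=\nu_0$ for all $\t'\ne\t$.

Suppose that $d_\t\ge\nu_0+1-l$. Then $\a=P_0(x_\t)\cap Z$ for a monomial $\nu_0$-cycle $Z$. Outside the excluded case we have ${\rm pt}_\t\cdot Z=0$, and Corollary \ref{cor} applies.

Suppose that $d_\t<\nu_0+1-l$. Then $d_{\t'}>\nu_0$ for some $\t'$. So $\a=\sum_{k\le n}\ch_k(H_{\t'})\cap\beta_k$, where $\beta_k$ has degree at least $\nu_0+1-k$ in $x_{\t'}$. The term $k=1$ is zero by \S\ref{flat} (b). The cycles $\a$ and $\ch_l(H_\t)\cap\beta_k$ are numerically trivial. Using (\ref{proj}) twice, we get
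$$\Xi_{\t,l}(\a)=\sum_{k\ge2}\Xi_{\t',k}\big(\ch_l(H_\t)\cap\beta_k\big).$$
This is zero by Corollary \ref{cor}. So (a) is proved.

Now let $d_{\t'}=\nu_0$ for all $\t'\ne\t$. Then $d_\t<\nu_0$, so (a) shows that $\Xi_{\t',l}(\a)=0$ for $\t'\ne\t,\bar\t$. If $l$ is even, let $\chi=1$. If $l$ is odd and $i\in E$, let $\chi(\t')=\t'(i)/i$. In both cases Theorem \ref{abelian} and the functional equation say that $\sum_{\t'}\chi(\t')\Xi_{\t',l}=0$, where $\t'$ runs over all embeddings. Hence $2\chi(\t)\Xi_{\t,l}(\a)=0$.

In these two cases we have in fact shown more:

(b) $\Xi_{\t,l}(P_0(x_\t)\cap Z)=0$ for all $P_0$ of degree $\nu_0+1-l$ and all $\nu_0$-cycles $Z$.

Indeed, $Z$ is the sum of a tautological cycle and a cycle killed by ${\rm pt}_\t$.

Suppose that $l$ is odd and $i\notin E$. Put $E'=E(i)$. The abelian scheme $\CA\otimes_{O_E}O_{E'}$, polarized by means of the trace form, has a definite embedding and the same set $\Sigma$. It defines a map from $\CF$ to the analogous flag scheme $\CF'$. If $\tilde\t$ extends $\t$, then $H_{\tilde\t}$ with its flags pulls back to $H_\t$, isometrically up to a constant. Also $\sum_{\tilde\t'\mid\t'}Z_l(\tilde\t,\tilde\t')=Z_l(\t,\t')$. So (b) for $\CF'$ implies (b) for $\CF$ by pushforward, and this covers the remaining monomials.

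Finally let $l>n$. The right side of (\ref{MR}) is zero, since $x_i^n\in I$. The class $\ach_l(H_\t)$ is a polynomial in the $\ach_k(H_\t)$, $k\le n$, without constant or linear terms. So the left side is zero by (\ref{proj}), \S\ref{flat} (b) and the cases already proved.
\end{proof}

\subsection{} Call a cycle on $S$ {\it residual} if it has degree zero against all tautological classes. By Poincar\'e duality for the tautological ring, every cycle is the sum of a tautological cycle and a residual one. In view of Theorem \ref{taut}, the formula (\ref{MR}) holds for $(\t,l)$ and all $\a$ if and only if

(*) $\<\ach_l(H_\t),\a\>=0$ for every residual cycle $\a$.

\begin{proposition}\label{low}
The condition (*) holds if $\t$ is not of higher rank, if $l\ge n$, or if $(n,l)=(4,3)$.
\end{proposition}

\begin{proof}
We may assume that $\t\in\Phi$. In the polynomial ring on the Chern classes of $\o_\t$ and $\eta_\t$, let $J$ be spanned by the homogeneous elements whose arithmetic classes are flat and pair to zero with all residual cycles. By (\ref{proj}), $J$ is an ideal. It contains $c_1(H_\t)$ by \S\ref{flat} (b).

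We show that $J$ contains the Segre class $s_j(\o_\t)$ for $j>s$. We may assume that $r\ge1$. This class lies in the ideal generated by the $\ch_k(H_\t)$, so it is flat. Let $\rho$ be the projection from the bundle of line quotients of $\o_\t$, whose universal quotient is $L_n$. With the appropriate sign convention, $\rho_*\ov L_n^{\,r-1+j}$ differs from $\hat s_j(\o_\t)$ by a universal form in the curvature \cite{Mou}. This form is invariant on the symmetric domain. It is thus a polynomial in Chern forms, and it integrates to zero over a residual cycle $\a$. Hence
$$\<\hat s_j(\o_\t),\a\>=\<\ov L_n^{\,n},L_n^{\,j-s-1}\cap\rho^*\a\>.$$
Lift the last cycle to a cycle $Z$ on $F$, by pulling back and multiplying by a tautological class of degree one on the fibers. Then $Z$ has degree zero against all tautological classes. So Theorem \ref{rigid} applies with $L=L_n$ and $\nu=n-1$, and all the $e_p$ vanish. Therefore $s_j(\o_\t)\in J$. The same argument with $L_1$ gives $s_j(\eta_\t)\in J$ for $j>r$.

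The quotient of the polynomial ring by these Segre classes is $H^*({\rm Gr})\otimes H^*({\rm Gr})$, where ${\rm Gr}={\rm Gr}(r,n)$. Here $\o_\t$ corresponds to the universal quotient bundle on the first factor, and $\eta_\t$ to the universal subbundle on the second. On ${\rm Gr}$, the classes $\ch_l$ of these two bundles are opposite. In each of the three cases, they are multiples of $c_1^l$: either ${\rm Gr}$ is a projective space or a point, or they vanish because $l\ge n$, or $H^{2l}({\rm Gr})$ has dimension one. Hence $\ch_l(H_\t)$ is divisible by $c_1(H_\t)$ in the quotient, and so it lies in $J$.
\end{proof}

\subsection{} Let $E_0$ be the maximal subfield of $E$ that is abelian over $\BQ$. For an embedding $\t$, let $\Psi(\t)$ be the set of embeddings of higher rank which agree with $\t$ on $E_0$.

\begin{theorem}\label{all}
Let $l\ge2$. The formula (\ref{MR}) holds for $(\t,l)$ and every cycle $\a$ in each of the following cases:

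(1) $\Psi(\t)=\{\t\}$;

(2) $\Psi(\t)=\{\t,\bar\t\}$ and $l$ is even;

(3) $\t$ is not of higher rank, or $l\ge n$, or $(n,l)=(4,3)$.
\end{theorem}

\begin{proof}
We check (*). Case (3) is Proposition \ref{low}. Let $\a$ be residual. For an embedding $a$ of $E_0$, put $h(a)=\sum_{\t'\mid a}\<\ach_l(H_{\t'}),\a\>$. Let $\chi$ be a character of ${\rm Gal}(E_0/\BQ)$. If $\chi$ has parity $(-1)^l$, then $\sum_a\chi(a)h(a)=0$ by Theorem \ref{abelian}, since $\a$ is residual. If $\chi$ has the other parity, then this sum vanishes by \S\ref{flat} (a). So $h=0$. By Proposition \ref{low}, only the embeddings of higher rank contribute to $h$. Thus
$$\sum_{\t'\in\Psi(\t)}\<\ach_l(H_{\t'}),\a\>=0 .$$
In case (1) this is (*). In case (2) the two terms are equal.
\end{proof}

Under the assumptions of Theorem \ref{main}, an embedding of higher rank is in case (1) if $E_0$ is imaginary, and in case (2) otherwise. This proves Theorem \ref{main}.

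\begin{example}
Let $n=2$ and let $S$ be a curve, with $r_\t=1$ at one place of the maximal totally real subfield $E^+$. The Kodaira--Spencer map identifies $\o_\t-\eta_\t$ with the canonical bundle $\ov{\mathcal K}$, metrized by $\|dz\|=2\,{\rm Im}\,z$. Numerically we have $\ach_2(H_\t)=\ov{\mathcal K}^2/4$ and $\ch_1(\o_\t)=\mathcal K/2$. So (\ref{MR}) becomes
$$\frac{\ov{\mathcal K}^2}{2\deg\mathcal K}=-\frac1{[E^+:\BQ]}\frac{\zeta'_{E^+}}{\zeta_{E^+}}(-1)-\frac12\quad\text{in }\BC/\Lambda .$$
This agrees with the formula of Yuan \cite{Yu}, which was proved by a different method and is not used above.
\end{example}

\subsection{}\label{open} The smallest case that we leave open in degree two is that of a curve in a Shimura variety with two places of signature $(2,2)$ that agree on $E_0$. Our proof shows that the two defects $\Xi_{\t,2}$ are opposite, and that they vanish on tautological cycles. We expect that (*) always holds, but we do not know how to separate these two places on residual cycles.

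\end{document}
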